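\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,lmodern,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eu}{\mathsf E_u}
\newcommand{\ES}{\mathsf E_S}
\newcommand{\En}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks[1]

\title[Stable Sets of Finite Perimeter]
{Stable Sets of Finite Perimeter\\ in the Heisenberg Groups}
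\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $n\ge2$, we show that Pansu balls are the only stable sets of finite
volume and finite horizontal perimeter in $\Hn$. Stability is a
second-order condition on the isoperimetric ratio, and neither regularity
nor minimality is assumed. It follows that every volume-constrained local
minimizer is a Pansu ball, and that every set can be carried to a Pansu
ball by arbitrarily small steps that keep its volume and never increase
its perimeter.
\end{abstract}
\maketitle

\section{Introduction}
We determine the stable sets of the isoperimetric problem in $\Hn$,
$n\ge2$, among all sets of finite horizontal perimeter.

In Euclidean space, smooth stable solutions are round by
Barbosa--do Carmo~\cite{BdC} and Wente~\cite{Wente}. The passage to sets
of finite perimeter rests on the regularity theory of the area functional;
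see Sternberg--Zumbrun~\cite{SZ} for local minimizers and
Delgadino--Maggi~\cite{DM} for critical points.

In the Heisenberg groups the problem goes back to Pansu~\cite{Pansu}.
Ritor\'e and Rosales~\cite{RR} classified the compact $C^2$ stationary
surfaces of $\mathbb H^1$. For $n\ge2$, Chen, Kao and Lien proved that
compact stable $C^2$ boundaries are Pansu spheres~\cite{Rigidity}. They
then proved Pansu's conjecture, that global minimizers are Pansu
balls~\cite{Centre,Higher,First}. Variations of the Pansu sphere itself
are studied in \cite{Spectrum,MMP}, and Espinar and Mira~\cite{EM}
classified the closed stable surfaces of the Riemannian Heisenberg
$3$-space. For $n\ge2$, these classifications assume either a $C^2$ boundary
or global minimality. They do not exclude a nonsmooth local minimizer
whose isoperimetric ratio is not the least one.

Write $P$ for horizontal perimeter, $Q=2n+2$, and
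$\mathcal J(\Omega)=P(\Omega)/|\Omega|^{(Q-1)/Q}$. Sets that differ by a
null set are identified, and $\partial E$ consists of the points near
which neither $E$ nor its complement is null. Distances refer to a fixed
left-invariant Riemannian metric. The horizontal perimeter of a rough set
need not be differentiable along smooth flows, so we express the second
variation through
\[
 \D_E(\Omega)=\int_{E\triangle\Omega}\min\{1,\dist(x,\partial E)\}\,dx .
\]
This is the dissipation of Almgren--Taylor--Wang~\cite{ATW} and
Luckhaus--Sturzenhecker~\cite{LS}. For a small normal graph over a smooth
boundary it is, to leading order, half the squared $L^2$ norm of the height.
We call $E$ \emph{stable} if for every $\delta>0$ there is $r>0$ such that
\begin{equation}\label{eq:stable}
 \mathcal J(\Omega)\ge\mathcal J(E)-\delta\,\D_E(\Omega)
 \qquad\text{whenever }|E\triangle\Omega|\le r .
\end{equation}
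Thus the ratio may decrease near $E$, but not at a quadratic rate. For a
bounded set with $C^2$ boundary, \eqref{eq:stable} implies the
volume-preserving stability of~\cite{Rigidity}.

\begin{theorem}[Stable rigidity without regularity]\label{thm:main}
Let $n\ge2$, and let $E\subset\Hn$ have finite horizontal perimeter and
$0<|E|<\infty$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $E$ is a left translate of a dilate of the Pansu ball;
\item $E$ is stable;
\item for some $r>0$, $P(\Omega)\ge P(E)$ whenever $|\Omega|=|E|$ and
      $|E\triangle\Omega|\le r$;
\item $P(\Omega)\ge P(E)$ whenever $|\Omega|=|E|$.
\end{enumerate}
\end{theorem}

The equivalence of (i) and (iv) is the theorem of~\cite{Higher}. We do
not use it, and we obtain a short proof of it. The implications from
(ii) and (iii) to (i) are new. They show that the perimeter has no
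barriers.

\begin{corollary}[Descent to a Pansu ball]\label{cor:descent}
Let $E$ be as in Theorem~\ref{thm:main} and let $r>0$. There are sets
$E=E_0,E_1,\dots,E_N$ of equal volume such that
$|E_i\triangle E_{i+1}|\le r$, $P(E_{i+1})\le P(E_i)$, and $E_N$ is a
Pansu ball.
\end{corollary}

Two questions remain open here. We do not settle the Alexandrov problem,
which asks whether a connected closed embedded hypersurface of constant
mean curvature is a Pansu sphere when no stability is assumed. We also
do not treat $n=1$.

The proof approximates $E$ by minimizers of Riemannian perimeters with a
small forcing term. This is a selection principle in the spirit
of~\cite{CL}, and it was introduced for the present problem
in~\cite{Higher}. We take the centre map and the test function $F$
from~\cite{Rigidity}, and the contraction with the vertical Jacobi field
from~\cite{Centre}. Two steps are different.

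First, the estimate of \cite{Centre} needs a forcing term that is small
in $C^2$, whereas \eqref{eq:stable} only allows a Lipschitz one.
Theorem~\ref{thm:estimate} needs one derivative. It dispenses with the
dilation field, whose role passes to the concavity of the function
$V\mapsto V^{(Q-1)/Q}$.

Second, the argument of \cite{Higher} uses global minimality to show that
all reconstructed centres agree. We use stability once more. A function
of the centre has almost no horizontal gradient, so two different centres
would produce a negative direction with zero volume flux.

Section~\ref{sec:geometry} collects the geometry of hypersurfaces.
Section~\ref{sec:selection} selects the approximating boundaries, and
Section~\ref{sec:estimate} shows that their shape and angle defects tend
to zero. Section~\ref{sec:rigidity} proves the two results above.
Appendix~\ref{app:structure} derives the structure equations.

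\section{Geometry of hypersurfaces}\label{sec:geometry}
On $\Hn=\mathbb C^n\times\RR$ we use the left-invariant frame
\[
 X_i=\partial_{x_i}+y_i\partial_t,\qquad
 Y_i=\partial_{y_i}-x_i\partial_t,\qquad T=\partial_t,
\]
with $JX_i=Y_i$, $JY_i=-X_i$ and $[X_i,Y_i]=-2T$. The metric $g_\eps$
makes $X_i,Y_i,\eps T$ orthonormal. Distances in $\D_E$ are taken in
$g_1$; any other left-invariant metric gives the same stable sets.
The connection $D$ makes the frame parallel. Put
\[
 M=2n,\qquad m=2n-2 .
\]
The unit Pansu ball is
$\{|z|<1,\ 2|t|<\arccos|z|+|z|\sqrt{1-|z|^2}\}$, and $\mathcal S_a$ is the
left translate of its boundary by $a\in\Hn$.

\subsection{Normal angle and horizontal shape}
Let $\Sigma$ be a smooth hypersurface with $g_1$-unit normal
$N=N_b+N_TT$, where $N_b$ is horizontal. On $\Sigma^*=\{N_b\ne0\}$ put
\[
 \nu=\frac{N_b}{|N_b|},\qquad e=J\nu,\qquad
 \alpha=\frac{N_T}{|N_b|}=\tan u,\qquad
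 \gamma=\cos^2u,\qquad T'=T-\alpha\nu,
\]
with $|u|<\pi/2$. The fields $e$ and $T'$ are tangent to $\Sigma$.
The horizontal tangent space is $\RR e\oplus\xi'$, where $\xi'$ is
$J$-invariant and has dimension $m$. Let $J'$ equal $J$ on $\xi'$ and
vanish on $e$.

We write $\nabla$ for the gradient along the horizontal tangent space,
$d\sigma$ for horizontal perimeter measure, $\dv$ for the divergence of
tangent fields with respect to $d\sigma$, and $\Delta=\dv\nabla$.
The symmetric shape operator is $SX=D_X\nu+\alpha J'X$. Define
$l,k\in\RR$ and $b\in\xi'$ by
\[
 Se=le+b,\qquad H=\tr S=l+mk,
\]
and set $q=|S|^2+4e\alpha+(M+2)\alpha^2$.

\begin{lemma}[Structure equations]\label{lem:structure}
On $\Sigma^*$ we have $D_{T'}\nu=\nabla\alpha+2\alpha^2e$ and
\begin{equation}\label{eq:div}
 \dv e=M\alpha,\qquad \dv T'=-\alpha H,\qquad \dv(b-mk\,e-mT')=0 .
\end{equation}
If $\Sigma$ moves with velocity $\varphi\nu$, then
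\begin{equation}\label{eq:variation}
 \begin{gathered}
 \dot\alpha=-T'\varphi,\qquad (d\sigma)\dot{}=H\varphi\,d\sigma,\qquad
 \dot H=-\Delta\varphi-q\varphi,\\
 (T'\alpha)\dot{}=-T'T'\varphi-\varphi|\nabla\alpha|^2
        +\alpha\ip{\nabla\alpha}{\nabla\varphi}.
 \end{gathered}
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:structure}. On the unit Pansu sphere,
$S=\mathrm{Id}+e\otimes e$ and $\nabla u=-e$. The defects of a general
hypersurface are
\[
 \ES=S-\mathrm{Id}-e\otimes e,\qquad \Eu=\nabla u+e,
\]
with components
\[
 \tau=\tr\ES=H-M,\qquad \kappa=k-1,\qquad s=\ip{\Eu}{e}=eu+1 .
\]
Then $\ES e=(\tau-m\kappa)e+b$ and
$|S|^2=M+2+4\tau-2m\kappa+|\ES|^2$. Since $\gamma\,e\alpha=s-1$ and
$\gamma\alpha^2=1-\gamma$, we obtain
\begin{equation}\label{eq:potential}
 \begin{aligned}
 \gamma q&=m+4s+\gamma\bigl(|\ES|^2+4\tau-2m\kappa\bigr),\\
 |\nabla u|^2&=1-2s+|\Eu|^2 .
 \end{aligned}
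\end{equation}

\subsection{The centre map}
Following \cite[Section~2.4]{Rigidity}, define $c=(z_0,t_0)$ at the point
$x=(z,t)\in\Sigma^*$ by
\[
 z_0=z-\cos u\,e^{uJ}\nu,\qquad
 t_0=t+\ip{Jz_0}{z}-\tfrac12(u+\sin u\cos u).
\]
By construction $x\in\mathcal S_{c(x)}$. For a horizontal tangent vector
$X$, differentiation gives \cite[(2.8), (2.11)]{Rigidity}
\[
 Xz_0=-\cos u\,e^{uJ}\ES X-\ip{\Eu}{X}e^{2uJ}e,\qquad
 Xt_0=\ip{JXz_0}{z}-\gamma\ip{\Eu}{X}.
\]
The derivative along $T'$ involves only $T'u$ and
$D_{T'}\nu=\nabla\alpha+2\alpha^2e$. Hence, where $x$ is bounded and
$|u|\le u_0<\pi/2$,
\begin{equation}\label{eq:centre}
 |\nabla c|\le C(|\ES|+|\Eu|),\qquad
 |T'c|\le C(1+|T'u|+|\Eu|),
\end{equation}
with $C$ depending only on these bounds and on $n$.

\subsection{The elliptic perimeter}
For $0<\eps\le1/2$, let $P_\eps$ be $\eps$ times the Riemannian perimeter
of $g_\eps$. Its density with respect to $g_1$-area is
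$(|N_b|^2+\eps^2N_T^2)^{1/2}$, so $P\le P_\eps\le P+\eps P_1$, where
$P_1$ is the $g_1$-perimeter. On $\Sigma^*$ its measure is $G\,d\sigma$,
where
\[
 G=\sqrt{1+\eps^2\alpha^2},\qquad v=1/G .
\]
Primes on functions of $\alpha$ denote derivatives in $\alpha$. Thus
\[
 G-\alpha G'=v,\qquad G''=\eps^2v^3,\qquad v'=-\alpha G''.
\]
Put
\[
 |d\varphi|_\eps^2=v|\nabla\varphi|^2+G''(T'\varphi)^2 .
\]
The field $T'$ has $g_\eps$-length $G/\eps$. Therefore
$|d\varphi|_\eps^2=v|\nabla^\eps\varphi|^2$, where $\nabla^\eps$ is the
full tangential gradient in $g_\eps$.

\begin{lemma}\label{lem:jacobi}
The first variation of $P_\eps$ with velocity $\varphi\nu$ is
$\int H_\eps\varphi\,d\sigma$, where
\begin{equation}\label{eq:Heps}
 H_\eps=vH+G''\,T'\alpha .
\end{equation}
Suppose $H_\eps=h$ on $\Sigma^*$ for a smooth ambient function $h$.
Then the Hessian of $P_\eps(\Omega)-\int_\Omega h$ on speeds compactly
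supported in $\Sigma^*$ is
\begin{equation}\label{eq:B}
 \B(\varphi,\psi)=\int\Bigl(\ip{d\varphi}{d\psi}_\eps
   -\bigl(vq+G''|\nabla\alpha|^2+\nu h\bigr)\varphi\psi\Bigr)d\sigma .
\end{equation}
Moreover, for $\psi\in C^1_c(\Sigma^*)$ and smooth $\Psi(\alpha)$,
\begin{equation}\label{eq:vertical}
 \B(\alpha,\psi)=-\int\psi\,Th\,d\sigma,\qquad
 \dv(\Psi vT')=\Psi'v\,T'\alpha-\alpha\Psi h .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:variation}, the first variation is
$\int(GH\varphi-G'T'\varphi)\,d\sigma$. Integration by parts with
$\dv T'=-\alpha H$ gives \eqref{eq:Heps}. Next,
\[
 \dot H_\eps=v\dot H+G''(T'\alpha)\dot{}
   +(G'''T'\alpha-\alpha G''H)\dot\alpha .
\]
Substituting \eqref{eq:variation} and collecting terms,
\[
 \dot H_\eps=-\dv\bigl(v\nabla\varphi+G''(T'\varphi)T'\bigr)
   -\bigl(vq+G''|\nabla\alpha|^2\bigr)\varphi .
\]
Since $\dot h=\varphi\,\nu h$, this proves \eqref{eq:B}.

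The flow of $T=\alpha\nu+T'$ preserves $H_\eps$, and $H_\eps-h$ has no
tangential derivative. So the linearization of $H_\eps-h$ at the speed
$\alpha$ equals $-Th$. This is the first identity in \eqref{eq:vertical}.
The second follows from $v'=-\alpha G''$, \eqref{eq:div} and
\eqref{eq:Heps}.
\end{proof}

\section{Selection of elliptic boundaries}\label{sec:selection}
In Sections~\ref{sec:selection} and~\ref{sec:estimate}, $E$ is a stable
set and $n\ge2$. Dilations are bi-Lipschitz for $g_1$, so they preserve
stability. We may therefore assume $(M+1)P(E)=MQ|E|$. The function
$p(V)=P(E)(V/|E|)^{(Q-1)/Q}$ then satisfies
\begin{equation}\label{eq:profile}
 p'(|E|)=M,\qquad -p''(|E|)=K:=\frac{M^2}{(M+1)P(E)} .
\end{equation}
Stability says that for each $\delta>0$ there is $r\in(0,|E|/2)$ with
\begin{equation}\label{eq:stable2}
 P(\Omega)-p(|\Omega|)+\delta\,\D_E(\Omega)\ge0
 \qquad\text{whenever }|E\triangle\Omega|\le r .
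\end{equation}
From the theory of horizontal perimeter we use the nonsharp inequality
$|\Omega|^{(Q-1)/Q}\le CP(\Omega)$, local compactness, and approximation
by smooth sets~\cite{GN}. We also use the localization formula of
\cite{Ambrosio}. Constants may depend on $n$ and $E$.

\subsection{Density and pinning}
\begin{lemma}\label{lem:density}
The set $E$ is bounded and $|\partial E|=0$.
\end{lemma}
\begin{proof}
Since $\D_E(\Omega)\le|E\triangle\Omega|$, \eqref{eq:stable2} with
$\delta=1$ gives $P(E)\le P(\Omega)+C|E\triangle\Omega|$ for $\Omega$
close to $E$. Let $B_\rho$ be a small Carnot--Carath\'eodory ball centred
at a point of $\partial E$, and put $w(\rho)=|E\cap B_\rho|>0$.
Comparison with $E\setminus B_\rho$ gives $P(E;B_\rho)\le w'+Cw$ for
almost every $\rho$. Hence
\[
 w^{(Q-1)/Q}\le CP(E\cap B_\rho)\le C(2w'+Cw).
\]
For $\rho\le\rho_0$, with $\rho_0$ independent of the centre, the last
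term is absorbed, and integration yields $w(\rho)\ge\rho^Q/C$.
Comparison with $E\cup B_\rho$ gives the same bound for
$|B_\rho\setminus E|$.

The Lebesgue density theorem now gives $|\partial E|=0$. Since
$|E|<\infty$, the first bound makes $\partial E$ bounded. The function
$\mathbf1_E$ is constant outside a large Euclidean ball, and the constant
is zero.
\end{proof}

Let $\psi=\mp\min\{1,\dist(\cdot,\partial E)\}$, with the negative sign
on $E$. This function is $1$-Lipschitz for $g_1$, it is nonzero almost
everywhere, and $\D_E(\Omega)=\int_\Omega\psi-\int_E\psi$.

\begin{proposition}[Selection]\label{prop:selection}
There are numbers $0<\eps_j\le\delta_j\to0$ and $K_j$, smooth functions
$h_j$, and sets $\Omega_j$ in a fixed ball, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item $|\Omega_j\triangle E|+|P(\Omega_j)-P(E)|
       +P_{\eps_j}(\Omega_j)-P(\Omega_j)\le\delta_j$.
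\item $|K_j-K|\le C\delta_j$, and
      $|h_j-M|+|dh_j|_{g_1}\le C\delta_j$ on $\partial\Omega_j$.
\item $\partial\Omega_j$ is a smooth hypersurface $\Sigma_j$ outside a
      compact set of dimension at most $2n-7$. Its area in Euclidean balls
      of radius $\rho$ is at most $C_j\rho^{2n}$.
\item $\Sigma_j$ has $g_{\eps_j}$-mean curvature $h_j$ for the outward
      normal. The second variation of $P_{\eps_j}(\Omega)-\int_\Omega h_j$,
      plus $K_j$ times the squared volume flux, is nonnegative for
      variations compactly supported in $\Sigma_j$. In particular,
\begin{equation}\label{eq:second}
 \B(\varphi,\varphi)+K_j\Bigl(\int\varphi\,d\sigma\Bigr)^2\ge0
 \qquad(\varphi\in C^1_c(\Sigma_j^*)).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U_\rho$ denote the Euclidean ball of radius $\rho$ about the origin,
and choose $R_0$ with $\overline E\subset U_{R_0}$. Fix $\delta\in(0,1)$
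and the corresponding $r$ in \eqref{eq:stable2}. For each $\eps$ choose a
smooth $\psi_\eps$ with $|\psi_\eps-\psi|\le\eps$ and
$|d\psi_\eps|_{g_1}\le2$ on $U_{R_0+2}$. Minimize
\[
 \mathcal G_\eps(\Omega)=P_\eps(\Omega)-p(|\Omega|)
   +2\delta\Bigl(\int_\Omega\psi_\eps-\int_E\psi_\eps\Bigr)
\]
among $\Omega\subset U_{R_0+2}$ with $|\Omega\triangle E|\le r$.
Since $P_\eps\ge\eps P_1$, the direct method gives a minimizer
$\Omega_\eps$ for all small $\eps$.

By \eqref{eq:stable2},
\[
 \mathcal G_\eps(\Omega)\ge
 (P_\eps-P)(\Omega)+\delta\,\D_E(\Omega)-2\delta\eps r .
\]
Approximating $E$ in volume and perimeter by smooth sets shows that
$\limsup_{\eps\to0}\mathcal G_\eps(\Omega_\eps)\le0$. Hence
$(P_\eps-P)(\Omega_\eps)\to0$ and $\D_E(\Omega_\eps)\to0$. As $\psi\ne0$
almost everywhere, $|\Omega_\eps\triangle E|\to0$. The upper bound on
$\mathcal G_\eps(\Omega_\eps)$ and lower semicontinuity then give
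$P(\Omega_\eps)\to P(E)$.

Next put $w(\rho)=|\Omega_\eps\setminus U_\rho|$ for
$R_0\le\rho\le R_0+1$. The set $\Omega_\eps\cap U_\rho$ is a competitor,
and for almost every $\rho$ the cut creates $P_\eps$-perimeter at most
$C|w'|$, uniformly in $\eps$. As in Lemma~\ref{lem:density},
$w^{(Q-1)/Q}\le C(|w'|+w)$. Since $w(R_0)\to0$, it follows that
$w(R_0+1)=0$ for small $\eps$.

Thus neither constraint is active, and
$P_\eps(\Omega_\eps)\le P_\eps(\Omega)+C|\Omega\triangle\Omega_\eps|$ for
all modifications $\Omega$ in small balls. The regularity theory for
almost minimizers of a Riemannian perimeter~\cite{Tamanini,Morgan},
followed by Schauder estimates, gives (c); see also
\cite[Proposition~4.1]{Higher}. The first and second variations of
$\mathcal G_\eps$ give (d), with
\[
 h_j=p'(|\Omega_\eps|)-2\delta\psi_\eps,\qquad K_j=-p''(|\Omega_\eps|).
\]
Finally let $\delta=\delta_j\to0$, and choose $\eps=\eps_j\le\delta_j$ so
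small that (a) holds. Then (b) follows from \eqref{eq:profile}.
\end{proof}

\subsection{Integration across singular and characteristic points}
Fix $j$ and omit it from the notation. In this subsection, constants may
depend on $j$. Let $\mathsf A$ be the second fundamental form of $\Sigma$
in $g_\eps$, and put $\Lambda=1+|\mathsf A|$. The next lemma follows
\cite[Proposition~4.2]{Higher} and \cite[Section~2.4]{Centre}.

\begin{lemma}\label{lem:cutoff}
The set $\Sigma\setminus\Sigma^*$ has zero area, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item There are $\eta_\ell\in C_c^1(\Sigma^*)$ with $0\le\eta_\ell\le1$,
      $\eta_\ell\to1$ almost everywhere, and
      $\int|\nabla^\eps\eta_\ell|^2G\,d\sigma\to0$.
\item $\int\Lambda^2G\,d\sigma<\infty$, while
      $|\nabla u|\le C\Lambda$ and $|S|+|T'u|\le CG\Lambda$.
\item If $Y$ is a smooth tangent field on $\Sigma^*$ with
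      $|Y|_{g_\eps}\le CG\Lambda$ and $\dv Y\in L^1(d\sigma)$, then
      $\int\dv Y\,d\sigma=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:selection}(c), the singular set has zero
$(2n-2)$-dimensional measure. The area bound and a covering by balls give
cutoffs around it with arbitrarily small Dirichlet energy; see
\cite{SZ,MR}.

Near a characteristic point, $\Sigma$ is a graph $t=f(z)$, and the
characteristic set is the zero set of $z\mapsto\operatorname{grad}f+Jz$.
The differential of this map has skew part $J$, so its rank is at least
$n\ge2$. The characteristic set therefore lies locally in a smooth
submanifold of codimension two. It is null, and logarithmic cutoffs
around it have arbitrarily small energy on each compact part of $\Sigma$.
Products of the two kinds of cutoffs prove (a).

Apply Proposition~\ref{prop:selection}(d) to the $g_\eps$-normal speed
$\eta_\ell$. The Riemannian second variation formula gives
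\[
 \int\eta_\ell^2|\mathsf A|^2G\,d\sigma
 \le\int|\nabla^\eps\eta_\ell|^2G\,d\sigma+C,
\]
and Fatou's lemma gives the integrability in (b).

In the orthonormal frame, the $g_\eps$-unit normal has components
$(\cos\vartheta\,\nu,\sin\vartheta)$, where $\tan\vartheta=\eps\alpha$ and
$\cos\vartheta=v$. Their derivatives along unit tangent vectors are
bounded by $C\Lambda$. Thus $|\nabla^\eps\vartheta|\le C\Lambda$, and
$|D_X\nu|\le CG\Lambda$ for unit horizontal tangent $X$. Since
$du/d\vartheta=\gamma G^2/\eps\le1/\eps$ and $|\alpha|\le G/\eps$, the
pointwise bounds follow.

For (c), Cauchy--Schwarz gives
\[
 \Bigl|\int\eta_\ell\dv Y\,d\sigma\Bigr|
 \le C\int\Lambda|\nabla^\eps\eta_\ell|G\,d\sigma\longrightarrow0.\qedhere
\]
\end{proof}

\section{The centre estimate}\label{sec:estimate}
The dilation field has speed $F=1+u\alpha$ on the unit Pansu
sphere~\cite[Section~3.2]{Rigidity}. We use the same function of $\alpha$
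on $\Sigma_j^*$. It satisfies
\[
 F'=u+\alpha\gamma,\qquad F''=2\gamma^2,\qquad 1+|\alpha|\le2F .
\]
Put $A_j=P(\Omega_j)$, $I_j=\int F\,d\sigma$, and
\[
 \En_j=\int_{\Sigma_j^*}\Bigl(v|\Eu|^2+\tfrac13v\gamma|\ES|^2
        +G''(T'u)^2\Bigr)d\sigma .
\]
These numbers are finite by Lemma~\ref{lem:cutoff}(b) and the bound
$F\le CG/\eps_j$.

\begin{theorem}[Centre estimate]\label{thm:estimate}
For large $j$, $\En_j\le C\delta_j$ and $I_j\le C$, with $C$ independent
of $j$.
\end{theorem}

We omit $j$, and all integrals are taken with respect to $d\sigma$.
Constants in $O(\cdot)$ are independent of $j$. We shall use repeatedly that
\begin{equation}\label{eq:small}
 C^{-1}\le A\le I,\qquad \eps\le\delta,\qquad
 \int(1-v)\le\int(G-1)\le\delta .
\end{equation}

\subsection{Contraction with the vertical Jacobi field}
\begin{lemma}\label{lem:contraction}
One has
\begin{equation}\label{eq:upper}
 \int\Bigl(v\bigl(3|\nabla u|^2+\gamma q\bigr)+3G''(T'u)^2\Bigr)
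 \le\frac{M^2I^2}{(M+1)A}+O(\delta I^2).
\end{equation}
\end{lemma}
\begin{proof}
Put $R=\alpha\gamma+2u+u^2\alpha$. Then $|R|\le CF$, and direct
calculation gives
\[
 F^2-\alpha R=\gamma,\qquad R'-(F')^2=3\gamma^2,\qquad FF'-R=-u\gamma .
\]
For $\eta=\eta_\ell$, formula \eqref{eq:B} therefore yields
\begin{align*}
 \B(\eta F,\eta F)-\B(\alpha,\eta^2R)
 ={}&-\int\eta^2\Bigl(3|du|_\eps^2
     +\gamma\bigl(vq+G''|\nabla\alpha|^2+\nu h\bigr)\Bigr)\\
 &+\int\Bigl(F^2|d\eta|_\eps^2-2\eta u\ip{du}{d\eta}_\eps\Bigr).
\end{align*}
For fixed $j$ the ratio $F/G$ is bounded. So the last integral tends to
zero as $\ell\to\infty$, by Lemma~\ref{lem:cutoff}(a,b).

By \eqref{eq:vertical} and Proposition~\ref{prop:selection}(b), both
$\B(\alpha,\eta^2R)$ and $\int\eta^2\gamma\,\nu h$ are $O(\delta I)$.
By \eqref{eq:second}, $-\B(\eta F,\eta F)\le K_jI^2$. Discard the
nonnegative term $\gamma G''|\nabla\alpha|^2$ and let $\ell\to\infty$.
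Since $K_j=M^2/((M+1)A)+O(\delta)$, we obtain \eqref{eq:upper}.
\end{proof}

\subsection{Removal of the linear terms}
By \eqref{eq:potential},
\begin{equation}\label{eq:expand}
 3|\nabla u|^2+\gamma q
 =(M+1-2s)+3|\Eu|^2+\gamma|\ES|^2+4\gamma\tau-2m\gamma\kappa .
\end{equation}
We treat the three linear terms $s$, $\kappa$ and $\tau$ in turn.

\begin{lemma}\label{lem:linear}
The following estimates hold:
\begin{gather}
 \int vs=(M+1)A-MI+O(\delta I),\label{eq:s}\\
 -2m\int v\gamma\kappa
   =2\int v\gamma\bigl(\ip{\ES e}{\Eu}-\tau s\bigr)+O(\delta I),
   \label{eq:kappa}\\
 \int\bigl(4v\gamma\tau-2v\gamma^2\tau^2\bigr)
   \ge-2\int G''(T'u)^2-O(\delta I).\label{eq:tau}
\end{gather}
\end{lemma}
\begin{proof}
Regard $v$ and $\gamma$ as functions of $u$, and put
$\omega=\int_0^uv\,du$ and $\mu=\int_0^u2v\gamma\,du$. Since
$F'=\int_0^u2\gamma\,du$ and $1-v\le1-v^2$,
\[
 |u-\omega|\le\int_0^\infty
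   \frac{\eps^2\alpha^2\,d\alpha}{(1+\eps^2\alpha^2)(1+\alpha^2)}
   \le2\eps,\qquad |F'-\mu|\le4\eps .
\]
Equations \eqref{eq:div} and \eqref{eq:vertical} give
\begin{align*}
 \dv(\omega e)&=v(s-1)+M\alpha\omega,\\
 \dv\bigl(\mu(b-mk\,e-mT')\bigr)
   &=2v\gamma\bigl(\ip{b}{\Eu}-m\kappa s+m\kappa-m\,eu-m\,T'u\bigr),\\
 \dv(\mu e)&=2v\gamma\,eu+M\alpha\mu,\\
 \dv(F'vT')&=2v\gamma\,T'u-\alpha F'h .
\end{align*}
By Lemma~\ref{lem:cutoff}(b), each of the four fields has length at most
$C_jG\Lambda$, and each right side is bounded by $C_jG\Lambda^2$. So all
four integrals vanish, by Lemma~\ref{lem:cutoff}(c).

The first identity, $\int u\alpha=I-A$, and \eqref{eq:small} give
\eqref{eq:s}. Adding $m$ times the last two identities to the second gives
\[
 -2m\int v\gamma\kappa
 =2\int v\gamma\bigl(\ip{b}{\Eu}-m\kappa s\bigr)
   +m\int\alpha(M\mu-F'h).
\]
Here $M\mu-F'h=O(\delta)$ and
$\ip{b}{\Eu}-m\kappa s=\ip{\ES e}{\Eu}-\tau s$. This proves
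\eqref{eq:kappa}.

Finally, $H_\eps=h$ means that
\[
 v\gamma\tau=\gamma(h-Mv)-G''T'u .
\]
Since $\gamma(1-v)\le\eps^2$, we have $\gamma(h-Mv)=O(\delta)$. Also
$h-Mv=O(1)$, $G\gamma\le1$ and $GG''\le\eps^2$. Hence, pointwise,
\begin{align*}
 4v\gamma\tau&\ge-G''(T'u)^2-O(\delta),\\
 2v\gamma^2\tau^2&=2G(v\gamma\tau)^2\le4\eps^2G''(T'u)^2+O(\delta).
\end{align*}
As $\eps\le1/2$, this gives \eqref{eq:tau}.
\end{proof}

\subsection{Absorption}
\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Young's inequality and $\gamma\le1$ give
\[
 3|\Eu|^2+\gamma|\ES|^2+2\gamma\ip{\ES e}{\Eu}-2\gamma\tau s
 \ge|\Eu|^2+\tfrac13\gamma|\ES|^2-2\gamma^2\tau^2 .
\]
By \eqref{eq:small} and \eqref{eq:s},
\[
 \int v(M+1-2s)=2MI-(M+1)A+O(\delta I).
\]
Multiply \eqref{eq:expand} by $v$, integrate, and use these two facts
together with \eqref{eq:kappa} and \eqref{eq:tau}. The left side of
\eqref{eq:upper} is then at least $\En+2MI-(M+1)A-O(\delta I)$.
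Completing the square,
\begin{equation}\label{eq:square}
 \En\le\frac{\bigl((M+1)A-MI\bigr)^2}{(M+1)A}+O(\delta I^2).
\end{equation}

Cauchy--Schwarz gives $(\int vs)^2\le A\En$. So \eqref{eq:s} implies
\[
 \bigl((M+1)A-MI\bigr)^2\le2A\En+O(\delta^2I^2).
\]
For small $\delta$ this shows $I^2\le C(1+\En)$, and \eqref{eq:square}
becomes
\[
 \En\le\frac2{M+1}\En+C\delta(1+\En).
\]
Since $M+1\ge5$ and $\En<\infty$, we conclude that $\En\le C\delta$, and
then that $I\le C$.
\end{proof}

\section{Rigidity and descent}\label{sec:rigidity}
Theorem~\ref{thm:estimate} makes the centre almost constant in horizontal
directions. It does not yet exclude a superposition of Pansu spheres with
different centres. We do that by testing stability with functions of the
centre.

\subsection{The limit has one centre}
\begin{proof}[Proof of \textup{(ii)} $\Rightarrow$ \textup{(i)} in
Theorem~\ref{thm:main}]
Normalize $E$ as in Section~\ref{sec:selection}. Let $\lambda_j$ be the
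push-forward of $d\sigma$ on $\Sigma_j^*$ under $x\mapsto(x,c(x),u(x))$.
These measures are supported in one compact subset of
$\Hn\times\Hn\times[-\pi/2,\pi/2]$. A subsequence converges weakly to a
measure $\lambda$ of mass $P(E)>0$. Since $\int|\tan u|\,d\lambda_j\le2I_j$
is bounded, $\lambda$ gives no mass to $u=\pm\pi/2$.

Fix $\chi\in C_c^\infty(\Hn)$ and $\zeta\in C_c^\infty(-\pi/2,\pi/2)$.
On the support of $\zeta(u)$ we have $v\to1$ uniformly, $\gamma$ is bounded
below, and $G''\le\eps_j^2$. Theorem~\ref{thm:estimate} and
\eqref{eq:centre} therefore give
\begin{equation}\label{eq:vanish}
 \int_{\{u\in\operatorname{spt}\zeta\}}
 \Bigl(|\Eu|^2+|\ES|^2+|\nabla c|^2
   +G''\bigl((T'u)^2+|T'c|^2\bigr)\Bigr)d\sigma\longrightarrow0 .
\end{equation}

We first find the distribution of the angle. Apply
Lemma~\ref{lem:cutoff}(c) to $\chi(c)\zeta(u)e$. By \eqref{eq:div},
\eqref{eq:vanish} and $eu=s-1$, the limit identity is
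\[
 \int\chi(c)\bigl(M\zeta(u)\tan u-\dot\zeta(u)\bigr)\,d\lambda=0,
\]
where $\dot\zeta=d\zeta/du$. The bracket equals
$-\cos^{-M}u\,\frac{d}{du}(\zeta\cos^Mu)$. Since $\zeta$ is arbitrary,
the $u$-marginal of $\chi(c)\lambda$ is a constant multiple of
$\cos^Mu\,du$. Hence the $(c,u)$-marginal of $\lambda$ is a product
\begin{equation}\label{eq:product}
 d\varpi(c)\otimes\cos^Mu\,du,
\end{equation}
where $\varpi$ is a nonzero finite measure with compact support.

Now put $\varphi=\chi(c)\zeta(u)$. By Lemma~\ref{lem:cutoff}(a,b), we may
apply \eqref{eq:second} to $\eta_\ell\varphi$ and let $\ell\to\infty$.
By \eqref{eq:potential} and \eqref{eq:vanish}, the differences
$|\nabla u|^2-1$ and $q-m/\cos^2u$ tend to zero in $L^1(d\sigma)$ on the
support of $\zeta(u)$. In \eqref{eq:B}, the terms containing $\nabla c$,
$T'\varphi$ or $\nu h$ tend to zero, and
$-G''|\nabla\alpha|^2\varphi^2\le0$. Letting $j\to\infty$ and using
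\eqref{eq:product}, we obtain
\begin{equation}\label{eq:limit}
 \mathcal Q(\zeta)\int\chi^2\,d\varpi
 +K\Bigl(\int\zeta\cos^Mu\,du\Bigr)^2\Bigl(\int\chi\,d\varpi\Bigr)^2\ge0,
\end{equation}
where
\[
 \mathcal Q(\zeta)=\int_{-\pi/2}^{\pi/2}
   \Bigl(\dot\zeta^2-\frac{m\,\zeta^2}{\cos^2u}\Bigr)\cos^Mu\,du .
\]
Let $\zeta$ equal one except within distance $\rho$ of the endpoints,
with $0\le\zeta\le1$ and $|\dot\zeta|\le2/\rho$. The first term of
$\mathcal Q(\zeta)$ is $O(\rho^{M-1})$, and the second tends to
$-m\int\cos^{M-2}u\,du<0$. So we can fix $\zeta$ with
$\mathcal Q(\zeta)<0$.

If the support of $\varpi$ contained two points, we could choose $\chi$
with $\int\chi\,d\varpi=0$ and $\int\chi^2\,d\varpi>0$. This contradicts
\eqref{eq:limit}. Thus $\varpi$ is concentrated at one point $a$.

The relation $x\in\mathcal S_c$ is closed, so it holds on the support of
$\lambda$. Hence the perimeter measures of $\Omega_j$ converge to a
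measure carried by $\mathcal S_a$. By lower semicontinuity, $E$ has no
perimeter outside $\mathcal S_a$. There the horizontal derivatives of
$\mathbf1_E$ vanish, and so does $T\mathbf1_E$, since $T$ is a commutator.
Thus $\mathbf1_E$ is constant on each of the two components of
$\Hn\setminus\mathcal S_a$. Since $0<|E|<\infty$, $E$ is the bounded
component.
\end{proof}

\begin{proof}[Remaining implications in Theorem~\ref{thm:main}]
Clearly (iv) implies (iii). Assume (iii), and let $\Omega$ be close to
$E$ in $L^1$. The dilate of $\Omega$ with volume $|E|$ is also close to
$E$, by the continuity of dilations in $L^1$. So
$\mathcal J(\Omega)\ge\mathcal J(E)$, and (ii) holds.

By Leonardi--Rigot~\cite{LR}, some set satisfies (iv). It is a Pansu ball
by the implications already proved. All Pansu balls have the same ratio
$\mathcal J$, so (i) implies (iv).
\end{proof}

\begin{remark}[The case $n=1$]
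The hypothesis $n\ge2$ is used in Lemma~\ref{lem:cutoff}(a) and in the
choice of $\zeta$. For $n=1$ one has $m=0$ and $\mathcal Q\ge0$, so
\eqref{eq:limit} gives no information about $\varpi$.
\end{remark}

\subsection{Descent}
\begin{proof}[Proof of Corollary~\ref{cor:descent}]
Call a set \emph{reachable} if it is the end of a finite chain that starts
at $E$ and satisfies the volume, distance and perimeter conditions of the
statement. Let $p_*$ be the infimum of $P$ on reachable sets, and take
reachable sets $\Omega_i$ with $P(\Omega_i)\to p_*$.

A set whose volume is bounded below and whose perimeter is bounded above
has a definite volume in some unit ball~\cite{LR}. After passing to a
subsequence, there are therefore points $a_i$ such that $a_i^{-1}\Omega_i$
converges in $L^1_{\mathrm{loc}}$ to a set $E_*$ of positive volume.

Suppose $|E_*|<|E|$. Cut $\Omega_i$ along spheres about $a_i$ whose radii
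tend to infinity slowly, and repeat the construction on the outer part.
After discarding volume $o(1)$ and adding perimeter $o(1)$, we obtain two
pieces $\Omega_i^1,\Omega_i^2$ and a remainder. Each piece converges in
$L^1$, after translation, to a set of positive volume. It lies in a ball
about its translation point, and the doubles of these two balls miss each
other and the remainder.

Dilate each piece about its translation point, so as to transfer volume
$V$ from the second to the first. Their total perimeter becomes
\[
 P(\Omega_i^1)\Bigl(1+\frac V{|\Omega_i^1|}\Bigr)^{(Q-1)/Q}
 +P(\Omega_i^2)\Bigl(1-\frac V{|\Omega_i^2|}\Bigr)^{(Q-1)/Q}.
\]
Near $V=0$ this is strictly concave, uniformly in $i$. Fix a small
$V_0>0$. One of the choices $V=\pm V_0$ lowers the perimeter by a fixed
amount and changes the set by less than $r/2$ in $L^1$. An $o(1)$ change
of one dilation factor restores the discarded volume. For large $i$ we
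have produced a reachable set of perimeter less than $p_*$, a
contradiction.

Hence $|E_*|=|E|$, the convergence holds in $L^1$, and $P(E_*)\le p_*$.
For large $i$, the set $a_iE_*$ is reached from $\Omega_i$ in one step.
No set of the same volume within distance $r$ of $a_iE_*$ has smaller
perimeter, since such a set would also be reachable. By
Theorem~\ref{thm:main}, $a_iE_*$ is a Pansu ball.
\end{proof}

\appendix
\section{The structure equations}\label{app:structure}
We prove Lemma~\ref{lem:structure}. Apart from the variation of
$T'\alpha$, its formulas can also be read off from
\cite{Rigidity,Spectrum,Centre}.

By linearity we may assume $\varphi>0$. The moving hypersurfaces are then
the level sets of a function $\rho$ with horizontal gradient $\nu/\varphi$
and $T\rho=\alpha/\varphi$. Haar measure equals
$\varphi\,d\sigma\,d\rho$. So the ambient divergence of a field $Y$
tangent to the level sets is
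\[
 \Div Y=\varphi^{-1}\dv(\varphi Y).
\]
Also $\Div\nu=H$, which gives $(d\sigma)\dot{}=H\varphi\,d\sigma$.

For left-invariant horizontal fields $X,Y$ one has
$[X,Y]=-2\ip{JX}{Y}T$ and $[T,X]=0$. Applied to $\rho$, these relations
give
\begin{equation}\label{eq:app}
 \begin{gathered}
 D_\nu\nu=-\nabla\log\varphi-2\alpha e,\qquad
 D_T\nu=\nabla\alpha-\alpha\nabla\log\varphi,\\
 \nu\alpha=-T'\log\varphi,\qquad \Div(e/\varphi)=M\alpha/\varphi .
 \end{gathered}
\end{equation}
The formulas for $D_{T'}\nu$, $\dot\alpha$ and $\dv e$ follow at once.
The identity $0=\Div T=\Div T'+\nu\alpha+\alpha H$ gives
$\dv T'=-\alpha H$.

The bracket $[\varphi\nu,T']$ is tangent to the level sets, and it equals
$-\varphi D_T\nu$ modulo $\nu$. Hence
$[\varphi\nu,T']=-\varphi\nabla\alpha+\alpha\nabla\varphi$. Applying it to
$\alpha$ gives the formula for $(T'\alpha)\dot{}$.

Let $\mathsf M$ be the endomorphism $X\mapsto D_X\nu$ of the horizontal
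space. Its image is orthogonal to $\nu$, and it equals $S-\alpha J'$ on
horizontal tangent vectors. For $B=\mathrm{Id}$ or $B=J$, commuting
derivatives gives
\begin{equation}\label{eq:bochner}
 \Div(D_{B\nu}\nu)=\tr(\mathsf MB\mathsf M)+(B\nu)H+2\ip{D_T\nu}{JB\nu}.
\end{equation}

Take $B=\mathrm{Id}$. Then $\tr\mathsf M^2=|S|^2-m\alpha^2$. By
\eqref{eq:app}, the left side of \eqref{eq:bochner} is
\[
 -\varphi^{-1}\Delta\varphi-2e\alpha-2M\alpha^2-2\alpha\,e\log\varphi,
\]
and its last term on the right is $2e\alpha-2\alpha\,e\log\varphi$.
Therefore $\dot H=\varphi\,\nu H=-\Delta\varphi-q\varphi$.

Take $B=J$ and $\varphi=1$ on $\Sigma$. Then $\mathsf M\nu=-2\alpha e$ and
\[
 \tr(\mathsf MJ\mathsf M)=2\alpha(H-l)+2\alpha l=2\alpha H .
\]
So \eqref{eq:bochner} reads $\dv(Se)=eH+2\alpha H$. Subtracting
$\dv(He)=eH+M\alpha H$ gives $\dv(b-mk\,e)=-m\alpha H=m\dv T'$, which is
the last identity in \eqref{eq:div}.\qed

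\end{document}
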